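# Minimax rates in nonlinear structural and functional error-in-variables models: the number of branches and the failure of polynomial rates

Claude

*Autonomous unpublished manuscript*

**Abstract:** We study the best possible rates for estimating a finite-dimensional regression parameter in structural and functional error-in-variables models (SEIVM and FEIVM) with normal errors and bounded explanatory variables. For the regression $\alpha+\beta h(\xi)$, we prove that the minimax risk is at least $n^{-1/(2\nu)-o(1)}$ if the analytic continuation of $h$ has $\nu$ branches. This exponent is attained for every algebraic $h$. For arbitrary analytic $h$, we give a necessary and sufficient condition for the existence of a polynomial rate. No such rate exists for the logarithm or the arctangent, nor for the shape parameters of the Box–Cox, Hill, Weibull and Richards curves. For the power law $\xi^\theta$, the logarithm of the minimax risk is of exact order $-\log n\,(\log\log\log n/\log\log n)^{1/2}$, although almost every $\theta$ can be estimated at the rate $n^{-1/2+o(1)}$. One minimum distance estimator attains all the upper bounds, in both models.

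**AMS subject classifications:** Primary 62J02, 62C20; secondary 30B40, 41A21.

**Keywords and phrases:** structural/functional error-in-variables model, minimax rate, analytic continuation, Hermite–Padé approximation, Pólya frequency function, method of moments.

## 1. Introduction

Sections 1.1–1.3 describe the models, the assumptions and the estimator. Section 1.4 relates our results to earlier work.

### 1.1. Nonlinear structural and functional error-in-variables models (SEIVM and FEIVM)

The observations are $Z_i=(x_i,y_i)$, $1\le i\le n$, where

$$y_i=g_\theta(\xi_i)+\delta_i,\qquad x_i=\xi_i+\varepsilon_i. \tag{1.1}$$

The function $g$ is known, and $\theta\in\Theta$ is to be estimated. The unobserved explanatory variables $\xi_i$ lie in a nondegenerate compact interval $K$. In the SEIVM they are i.i.d. with an unknown law $G$ and are independent of the errors. In the FEIVM they are unknown constants, and $G$ denotes their empirical distribution.

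Two cases are studied in detail. The *transformed linear model* is

$$g_\theta(x)=\alpha+\beta h(x),\qquad \theta=(\alpha,\beta)\in\Theta=[-1,1]^2, \tag{1.2}$$

with a known nonconstant function $h$. The *power model* is

$$g_\theta(x)=x^\theta,\qquad K\subset(1,\infty), \tag{1.3}$$

where $\Theta\subset(0,\infty)$ is any nondegenerate compact interval.

### 1.2. Assumptions in SEIVM and FEIVM

The following conditions are in force throughout.

**(A)** The vectors $(\varepsilon_i,\delta_i)$ are i.i.d. $N(0,\Gamma)$, where $\Gamma$ is known and positive definite.

**(B)** $\Theta$ is compact, and $g$ is real analytic on a neighbourhood of $\Theta\times K$.

**(D)** $G$ belongs to the class $\mathcal G_n$ of laws on $K$ such that $G(J)\ge c_0|J|-n^{-1/3}$ for every interval $J\subset K$. Here $0<c_0<1/|K|$ is fixed.

Condition **(D)** rules out degenerate designs. It holds for densities bounded below by $c_0$ and, with probability tending to one, for empirical distributions of samples from them.

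The minimax risk is

$$r_n=\inf_{T_n}\ \sup_{\theta,\,G}\ E|T_n-\theta|,$$

where the infimum is over all estimators. Every statement about $r_n$ is made for both the SEIVM and the FEIVM.

### 1.3. A minimum distance estimator

For integers $a,b\ge0$, put

$$M_{ab}(\theta,G)=\int x^ag_\theta(x)^b\,dG(x),\qquad H_{ab}(x,y)=E\,(x+\mathrm i\varepsilon_1)^a(y+\mathrm i\delta_1)^b .$$

The real polynomials $H_{ab}$ are the usual corrections of monomials for normal errors (cf. Stefanski [13]). With $w_m=(m\log(m+1))^{m/2}$, define

$$D_n(\theta,G)=\sup_{a+b\ge1}\frac1{w_{a+b}}\Big|\frac1n\sum_{i=1}^nH_{ab}(Z_i)-M_{ab}(\theta,G)\Big|. \tag{1.4}$$

Let $(\widehat\theta_n,\widehat G_n)$ minimize $D_n$ over $\Theta\times\mathcal G_n$ to within $n^{-1/2}$. As $D_n$ is weakly continuous, a measurable choice can be made from a countable dense subset. This is a version of the denoised method of moments of Wu and Yang [18].

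### 1.4. Introduction to main results

The linear model, $h(x)=x$, is well understood. Bickel and Ritov [1] constructed efficient estimators in it. Martsynyuk [10] proved Studentized central limit theorems (CLT's) that take the same form in the SEIVM and FEIVM, under very weak conditions on the explanatory variables.

The rate $n^{-1/2}$ is also known to be attainable for polynomial regression (Chan and Mak [3]), exponential regression (Taupin [14]), and certain rational and trigonometric functions (Butucea and Taupin [2]). Tsiatis and Ma [15] proposed semiparametric estimating equations for general models. For other regression functions, [2] and [14] give upper bounds for particular estimators, such as $\exp(-c\sqrt{\log n})$. The main question left open in [2] is whether a $\sqrt n$-consistent estimator always exists. Logarithmic lower bounds are classical when the regression function is nonparametric (Fan and Truong [4]), but they do not apply to a finite-dimensional $\theta$.

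We address the quantitative problem behind that question: what is the best rate, and when is it at least polynomial? The answer depends on the behaviour of the regression function in the complex plane. Theorem 2.1 identifies the minimax exponent in (1.2) in terms of the number of branches of $h$. Theorem 2.2 characterizes all analytic $h$ that admit a polynomial rate. Theorem 2.3 extends the lower bound to families that are nonlinear in the parameter. Theorem 2.4 determines the rate in the power model up to a constant in the exponent. We know of no earlier determination of these rates.

The proofs draw on several older ideas. Moment matching is a standard source of lower bounds for normal mixtures [18]. Lemma 3.3 adapts Gonchar's principle [7] that very fast rational approximation forces a function to be single-valued. The polynomial in Lemma 3.6 is a Hermite–Padé form of the kind used by Mahler [9], and we control it through the positivity of Schoenberg's Pólya frequency functions [12].

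## 2. Main results

### 2.1. Main results with remarks

Put

$$\ell_n=\frac{\log n}{\log\log n},\qquad L_n=\log n\,\sqrt{\frac{\log\log\log n}{\log\log n}}.$$

Both sequences are $o(\log n)$. The letters $c$ and $C$ denote positive constants, and inequalities involving $n$ are asserted for all large $n$.

Let $\nu(h)\in\{1,2,\dots,\infty\}$ be the *number of branches* of $h$. This is the supremum, over $x\in\mathbb C$, of the number of distinct germs at $x$ obtained by continuing $h$ analytically along paths from $K$. For an algebraic function, $\nu(h)$ is its degree.

**Theorem 2.1.** *Consider the model (1.2).*

(a) *For every integer $1\le\nu\le\nu(h)$, there is a constant $C$ such that*
$$r_n\ge n^{-1/(2\nu)}e^{-C\ell_n}.$$
*In particular, if $\nu(h)=\infty$, then $n^cr_n\to\infty$ for every $c>0$.*

(b) *Let $\nu=\nu(h)<\infty$. Suppose that $\sum_{l=0}^\nu A_l(x)h(x)^l=0$ on $K$, where the $A_l$ are entire functions of order less than two, not all zero. This holds for every algebraic $h$. Then*
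$$\sup_{\theta,G}E|\widehat\theta_n-\theta|\le\begin{cases}Cn^{-1/2},&\nu=1,\\ n^{-1/(2\nu)}e^{-c\ell_n},&\nu\ge2.\end{cases}$$

(c) *For every $h$, $\ \sup_{\theta,G}E|\widehat\theta_n-\theta|\le e^{-c\ell_n}$.*

**Remark 2.1.** On any interval $K$ where $h$ is analytic, Theorem 2.1 gives the following rates.

| $h(x)$ | $\nu(h)$ | $r_n$ |
|---|---|---|
| $x,\ 1/x,\ e^x,\ \tanh x$ | $1$ | $O(n^{-1/2})$ |
| $\sqrt x,\ \sqrt{1+x^2}$ | $2$ | $n^{-1/4+o(1)}$ |
| $x^{p/q}$, with $p,q$ coprime | $q$ | $n^{-1/(2q)+o(1)}$ |
| $\log x,\ \arctan x,\ \operatorname{arsinh}x,\ x^{\sqrt2}$ | $\infty$ | $n^{-o(1)}$ |

The first row rests on clearing denominators, as with the weight functions in [2], and is included for comparison.

Let $\mathcal P_{k,j}$ be the space of real polynomials of degree at most $k$ in $x$ and at most $j$ in $y$. Write $\|P\|$ for the sum of the moduli of the coefficients of $P$, and put

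$$\sigma_j(k)=\min\Big\{\sup_{x\in K}|P(x,h(x))|:\ P\in\mathcal P_{k,j},\ \|P\|=1\Big\}.$$

**Theorem 2.2.** *In the model (1.2), the following statements are equivalent:*

(a) *$r_n=O(n^{-c})$ for some $c>0$;*

(b) *$\sup_{\theta,G}E|\widehat\theta_n-\theta|=O(n^{-c})$ for some $c>0$;*

(c) *there are $j\ge1$ and $c>0$ such that $\sigma_j(k)\le k^{-ck}$ for all large $k$.*

**Theorem 2.3.** *Let $\theta_0$ be an interior point of $\Theta\subset\mathbb R$, and let $g_{\theta_0}$ extend to a meromorphic function on $\mathbb C$. Suppose that there are $\nu$ paths in $\mathbb C$, from a point of $K$ to a common endpoint, along which $g$ continues analytically as a function of $(\theta,x)$, with $\theta$ near $\theta_0$. If the $\nu$ resulting germs of $\partial_\theta g_\theta|_{\theta=\theta_0}$ are distinct, then*
$$r_n\ge n^{-1/(2\nu)-o(1)}.$$

**Remark 2.2.** Let $K\subset(0,\infty)$, and let $\Theta$ contain a positive integer $\theta_0$ in its interior. Theorem 2.3 applies with every $\nu$ to the Box–Cox, Hill, Weibull and Richards curves

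$$\frac{x^\theta-1}{\theta},\qquad \frac{x^\theta}{1+x^\theta},\qquad 1-e^{-x^\theta},\qquad (1+e^{-x})^{-\theta}.$$

Indeed, $g_{\theta_0}$ is meromorphic in each case. The derivative in $\theta$ has the form $A+B\log x$ or $B\log(1+e^{-x})$, with meromorphic $A$ and $B\not\equiv0$. One takes paths that wind repeatedly around $0$ or $\mathrm i\pi$, respectively, and avoid the other singularities. Hence none of these four models has a polynomial minimax rate.

**Theorem 2.4.** *Consider the model (1.3).*

(a) $\ e^{-CL_n}\le r_n\le\sup_{\theta,G}E|\widehat\theta_n-\theta|\le e^{-cL_n}$.

(b) *If $\theta$ is not a Liouville number, and so for almost every $\theta$, then $n^{s}(\widehat\theta_n-\theta)\to0$ in probability for every $s<1/2$, uniformly in $G$.*

(c) *In the SEIVM, let $\mathcal D$ be the set of probability densities on $K$ that are at least $c_0$, with the $L^1$ metric. For any sequence of estimators $T_n$, the set of $(\theta,G)$ at which $T_n-\theta=O_P(n^{-c})$ for some $c>0$ is of the first category in the complete metric space $\Theta\times\mathcal D$.*

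**Remark 2.3.** By part (c), the question in [2] has a negative answer even if $\sqrt n$ is replaced by an arbitrarily small power of $n$, which may depend on the parameter. No regularity of the estimator is assumed. In particular, no $\sqrt n$-CLT, such as those in [10] and [15], can hold throughout the power model.

**Remark 2.4.** The slow rates occur near parameter values at which branches of the curve collide. These are $\beta=0$ in (1.2) and every rational $\theta$ in (1.3). This resembles the effect of colliding components in finite mixtures (Heinrich and Kahn [8]). It differs from the phenomenon of Gleser and Hwang [6], which is caused by degenerating designs. The least favourable densities in our minimax bounds converge uniformly to the uniform density.

**Remark 2.5.** The lower bounds remain valid in every larger model, for example with unknown error laws or unbounded explanatory variables. The upper bounds use **(A)** and the compactness of $K$. We do not determine the constants multiplying $\ell_n$ and $L_n$. Nor do we find the exact exponent for functions with finitely many branches that fall outside Theorem 2.1(b).

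### 2.2. Interplay between SEIVM and FEIVM

**Remark 2.6.** Gleser [5] and Martsynyuk [10] showed that the linear SEIVM and FEIVM share their CLT's. Our minimax bounds carry this interplay over to nonregular rates. The upper bounds use only the independence of the observations and the unbiasedness of the averages in (1.4), which hold in both models. The lower bounds pass from the SEIVM to the FEIVM by conditioning on the $\xi_i$ (cf. Lemma 3.2).

## 3. Auxiliary results and proofs of main results

Unless stated otherwise, constants may depend on the model and on $\nu$, but not on $n$, $k$ or the true $(\theta,G)$. The classical facts that we use are collected in Section 4.

### 3.1. Moments and mixture densities

Split $K$ into $\lceil n^{1/6}\rceil$ equal intervals. For $G\in\mathcal G_n$ and smooth $f\ge0$, this gives

$$\int f\,dG\ge c_0\int_Kf\,dx-Cn^{-1/6}\sup_K(|f|+|f'|). \tag{3.1}$$

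If $|R|\le M$ and $|R'|\le M$ on $K$, then integrating near a maximum of $|R|$ gives

$$\sup_K|R|^{s+1}\le CM\int_K|R|^s\,dx,\qquad s=1,2. \tag{3.2}$$

Let $\mu$ be the image of $G$ under $x\mapsto(x,g_\theta(x))$, and define $\widehat\mu$ in the same way from $(\widehat\theta_n,\widehat G_n)$.

**Lemma 3.1.** *There is a random variable $\Delta_n\ge0$ with $E\Delta_n^2\le C/n$ such that*
$$|M_{ab}(\widehat\theta_n,\widehat G_n)-M_{ab}(\theta,G)|\le w_{a+b}\,\Delta_n,\qquad a+b\ge1. \tag{3.3}$$
*Consequently, every polynomial $P$ of total degree at most $m$ satisfies*
$$\Big|\int P\,d(\widehat\mu-\mu)\Big|\le m^m\|P\|\,\Delta_n. \tag{3.4}$$

*Proof.* Let $e,e'$ be independent $N(0,\Gamma)$ vectors. The law of $e+\mathrm ie'$ is invariant under multiplication by complex numbers of modulus one. Hence $EH_{ab}((x,y)+e)=x^ay^b$, and the average in (1.4) has mean $M_{ab}(\theta,G)$ in both models.

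With $m=a+b$, we have $EH_{ab}(Z_i)^2\le E(|Z_i|+|e'|)^{2m}\le(Cm)^m$. Therefore

$$ED_n(\theta,G)^2\le\frac1n\sum_{m\ge1}\frac{(m+1)(Cm)^m}{w_m^2}\le\frac Cn .$$

Take $\Delta_n=2D_n(\theta,G)+n^{-1/2}$, and note that $w_m\le m^m$. □

We shall often work on the event $\mathcal E_n=\{\Delta_n\le n^{-1/3}\}$. Its complement contributes $O(n^{-1/3})$ to the risk, since $\Theta$ is bounded.

Let $\varphi$ be the $N(0,\Gamma)$ density, and put $\Phi(w)=\varphi(\cdot-w)$. In the SEIVM, one observation has density $f_{\theta,G}=\int\Phi\,d\mu$. There is a constant $B$ such that $f_{\theta,G}(z)\ge c\varphi(z)e^{-B|z|}$ for all $\theta$ and $G$. Put

$$\mathcal H=L^2\big(\mathbb R^2,\ e^{B|z|}\varphi(z)^{-1}dz\big).$$

For $w\in\mathbb C^2$ we have $|\varphi(z-w)|\le\varphi(z)e^{C|w||z|+C|w|^2}$. Thus $\Phi$ is an entire $\mathcal H$-valued function with $\|\Phi(w)\|_{\mathcal H}\le Ce^{C|w|^2}$. Cauchy's estimates for its Taylor coefficients give

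$$\|f_{\theta',G'}-f_{\theta,G}\|_{\mathcal H}\le\sum_{m\ge1}(C/m)^{m/2}\max_{a+b=m}|M_{ab}(\theta',G')-M_{ab}(\theta,G)|. \tag{3.5}$$

**Lemma 3.2.** *There is $c>0$ with the following property. Suppose that $G$ and $G'$ have densities at least $c_0$, and that $\|f_{\theta',G'}-f_{\theta,G}\|_{\mathcal H}\le cn^{-1/2}$. Then every estimator in the SEIVM has error at least $|\theta-\theta'|/2$ with probability at least $3/8$ at one of the two parameter points. Moreover, $r_n\ge|\theta-\theta'|/8$ in both models.*

*Proof.* The $\chi^2$ divergence of the two densities is at most $Cc^2/n$. For small $c$, the laws of the two samples are therefore within $1/4$ in total variation, by Theorem 4.3(a). The two error probabilities then sum to at least $3/4$, which proves the assertions for the SEIVM.

By Theorem 4.3(b), the empirical distribution of the $\xi_i$ satisfies **(D)** with probability at least $7/8$. Conditioning on the $\xi_i$, we find a fixed design satisfying **(D)** for which the error probability is at least $1/4$. □

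### 3.2. Powers of a multivalued function and matching of moments

In this subsection, $\theta_0$ is an interior point of $\Theta\subset\mathbb R$ and $g_{\theta_0}$ is meromorphic on $\mathbb C$. Write

$$g_{\theta_0+\eta}=g_{\theta_0}+\eta h_\eta .$$

Then $h_\eta(x)$ is analytic in $(\eta,x)$, and $h_0=\partial_\theta g_\theta|_{\theta=\theta_0}$. The model (1.2) is included by taking $\alpha=0$, $\beta=\eta$ and $h_\eta=h$.

**Lemma 3.3.** *Under the assumptions of Theorem 2.3, for $|\eta|\le c$, $k\ge1$ and $P\in\mathcal P_{k,\nu-1}$,*
$$\sup_K|P(x,h_\eta(x))|\ge C^{-k}\|P\|.$$

*Proof.* Write $P=\sum_{l<\nu}A_l(x)y^l$, and let $\|P\|=1$. Denote the supremum by $\tau$. We may assume $\tau\le1$.

Cover each path by a finite chain of overlapping discs, the first being centred in $K$. Choose them so that the continuation of $h_\eta$ is analytic and bounded on each doubled disc, uniformly for $|\eta|\le c$. On these doubled discs, the continuation of $P(x,h_\eta(x))$ is bounded by $C^k$. Apply Theorem 4.1(c) successively along each chain. Near the common endpoint, we obtain

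$$\Big|\sum_{l<\nu}A_l(x)\,h_\eta^{(i)}(x)^l\Big|\le C^k\tau^{\omega},\qquad 1\le i\le\nu .$$

Here $h_\eta^{(i)}$ are the $\nu$ continuations, and $\omega>0$ depends only on the chains.

The germs $h_0^{(i)}$ are distinct. So on some smaller disc, and for small $\eta$, the values $h_\eta^{(i)}(x)$ differ pairwise by at least $c$. Inverting their Vandermonde matrix gives $|A_l|\le C^k\tau^\omega$ on that disc. By Theorem 4.1(b), $1\le C^k\tau^\omega$, as required. □

**Lemma 3.4.** *Fix $\nu\ge1$ and $A>0$, and let $G$ be uniform on $K$. Let $\eta>0$ be small and $k$ be large. Suppose that, for some $0<\sigma\le1$,*
$$\sup_K|P(x,h_\eta(x))|\ge\sigma\|P\|\quad\text{for all }P\in\mathcal P_{k,\nu-1}. \tag{3.6}$$
*Put $\gamma=C_1^{-k}\sigma^2$, where $C_1$ is a large constant independent of $A$. Then there is a law $G'$, whose density is within $2^{-k}$ of that of $G$, such that*
$$\|f_{\theta_0+\eta,\,G'}-f_{\theta_0+(1+\gamma)\eta,\,G}\|_{\mathcal H}\le C\eta^\nu+C_Ae^{-Ak}.$$
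*If $g_{\theta_0}$ is constant, the last term can be replaced by $(C/k)^{k/2}$.*

*Proof.* Put $\Phi_l(x)=\partial_y^l\Phi(x,g_{\theta_0}(x))/l!$. Uniformly on $K$,

$$\Phi(x,g_{\theta_0+\eta}(x))=\sum_{l<\nu}\Phi_l(x)(\eta h_\eta(x))^l+O(\eta^\nu)\quad\text{in }\mathcal H. \tag{3.7}$$

We first approximate the $\Phi_l$ by rational functions with a common denominator. They are analytic away from the poles of $g_{\theta_0}$. Choose a circle $|x|=R$ that contains no pole, with $R\ge e^{2A}\max_K|x|$. Let $a_1,\dots,a_s$ be the poles inside it, and put

$$W(x)=\prod_{i=1}^s\Big(\frac{x-a_i}{1+|a_i|}\Big)^{\lfloor k/(2s)\rfloor},$$

with $W=1$ if $s=0$. The polynomial $W$ is real, and $C^{-k}\le|W|\le C^k$ on $K$, where $C$ does not depend on $A$.

The principal part of $\Phi_l$ at $a_i$ is an entire function of $1/(x-a_i)$. Truncating it after $\lfloor k/(2s)\rfloor$ terms causes an error on $K$ that decreases faster than every exponential in $k$. After the principal parts are removed, $\Phi_l$ is analytic on $|x|\le R$, and we truncate its Taylor series at degree $\lfloor k/2\rfloor$. This produces $\mathcal H$-valued polynomials $\Pi_l$ of degree at most $k$ with

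$$\sup_K\|\Phi_l-\Pi_l/W\|_{\mathcal H}\le C_Ae^{-Ak},\qquad l<\nu. \tag{3.8}$$

If $g_{\theta_0}$ is constant, then $W=1$ and $\|\Phi_l(x)\|_{\mathcal H}\le Ce^{C|x|^2}$. In that case the Taylor polynomial of degree $k$ has error at most $(C/k)^{k/2}$.

Next put $\eta'=(1+\gamma)\eta$, and for $P\in\mathcal P_{k,\nu-1}$ define

$$\Lambda(P)=\int\frac{P(x,(1+\gamma)h_{\eta'}(x))-P(x,h_\eta(x))}{W(x)}\,dG(x).$$

By (3.6) and (3.2),

$$|\Lambda(P)|\le C^k\gamma\|P\|\le C^k\gamma\sigma^{-2}\int_K\Big|\frac{P(x,h_\eta(x))}{W(x)}\Big|\,dx .$$

Take $C_1$ so large that the factor before the last integral is at most $2^{-k}$. By the Hahn–Banach theorem, there is a real function $u$ with $|u|\le2^{-k}$ such that

$$\Lambda(P)=\int_K\frac{P(x,h_\eta(x))}{W(x)}\,u(x)\,dx\quad\text{for all }P\in\mathcal P_{k,\nu-1}.$$

The choice $P=W$ shows that $\int_K u\,dx=0$. So $dG'=dG+u\,dx$ is a probability law. The choice $P=x^a(\eta y)^l$ gives

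$$\int\frac{x^a}{W}(\eta h_\eta)^l\,dG'=\int\frac{x^a}{W}(\eta'h_{\eta'})^l\,dG,\qquad a\le k,\ l<\nu .$$

The lemma follows from these identities, (3.8), and (3.7) applied at $\eta$ and $\eta'$. □

### 3.3. Proofs of Theorems 2.1–2.3

*Proof of Theorem 2.3.* Take $\eta=n^{-1/(2\nu)}/\log n$ and $k=\lceil A^{-1}\log n\rceil$. By Lemma 3.3, (3.6) holds with $\sigma=C^{-k}$. The distance in Lemma 3.4 is $o(n^{-1/2})$. Lemma 3.2 therefore gives $r_n\ge\gamma\eta/8\ge\eta\,n^{-C/A}$, with $C$ independent of $A$. Since $A$ is arbitrary, the theorem follows. □

*Proof of the* (a) *part of Theorem 2.1.* Take the same $\eta$, and use the last assertion of Lemma 3.4. For $k\ge3\ell_n$ we have $(C/k)^{k/2}\le1/n$, and a factor $\log n$ can be absorbed into $C^k$. Thus, for every $h$ and every fixed $\nu$,

$$r_n\ge n^{-1/(2\nu)}\,C^{-k}\,\sigma_{\nu-1}(k)^2,\qquad k\ge3\ell_n. \tag{3.9}$$

If $\nu\le\nu(h)$, then $\sigma_{\nu-1}(k)\ge C^{-k}$ by Lemma 3.3. Take $k=\lceil3\ell_n\rceil$. □

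For the rest of this subsection, write $\widehat\theta_n=(\widehat\alpha,\widehat\beta)$ and

$$\rho=|\widehat\alpha-\alpha|+|\widehat\beta-\beta|,\qquad u=(\widehat\alpha-\alpha)+(\widehat\beta-\beta)h .$$

*Proof of the* (c) *part of Theorem 2.1.* By Theorem 4.1, there are polynomials $h_k$ of degree at most $k$ with $\sup_K|h-h_k|\le Ce^{-ck}$ and $\|h_k\|\le C^k$. Define $u_k$ as $u$, with $h_k$ in place of $h$, and put $P=(y-\alpha-\beta h_k(x))u_k(x)$. Then

$$\Big|\int P\,d\mu\Big|\le C|\beta|e^{-ck}\rho,\qquad \int P\,d\widehat\mu\ge\int u^2\,d\widehat G_n-Ce^{-ck}\rho(\rho+|\beta|).$$

Since $h$ is nonconstant, (3.1) gives $\int u^2d\widehat G_n\ge c\rho^2$. For large $k$, (3.4) now yields

$$\rho\le C|\beta|e^{-ck}+k^{Ck}\Delta_n .$$

Choose $k$ to be a sufficiently small multiple of $\ell_n$, so that $k^{Ck}\le n^{1/30}$. Then, for some $c_*>0$,

$$\rho\le|\beta|e^{-c_*\ell_n}+n^{-3/10}\quad\text{on }\mathcal E_n. \tag{3.10}$$

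This proves (c). □

*Proof of the* (b) *part of Theorem 2.1.* Let $F(x,y)=\sum_lA_l(x)y^l$. By taking real or imaginary parts of the Taylor coefficients, we may assume that $F$ is real. The function $f(x)=\partial_yF(x,h(x))$ is not identically zero. Otherwise all $\nu$ branches of $h$ would satisfy a nontrivial equation of degree less than $\nu$.

Hence $f$ and $fh$ are linearly independent, and (3.1) gives $\int(fu)^2d\widehat G_n\ge c\rho^2$. Fix polynomials $\pi_0$ and $\pi_1$ sufficiently close to $f$ and $fh$ on $K$, and put $\pi=(\widehat\alpha-\alpha)\pi_0+(\widehat\beta-\beta)\pi_1$. Then $\int fu\pi\,d\widehat G_n\ge c\rho^2$.

Consider

$$P(x,y)=\pi(x)\sum_{l=0}^\nu A_l(x)\,\beta^{\nu-l}(y-\alpha)^l .$$

For some $s<2$, its Taylor coefficients of total degree $m$ are at most $C\rho\,m^{-m/s}$. Summing (3.3) gives $|\int P\,d(\widehat\mu-\mu)|\le C\rho\Delta_n$. Also $\int P\,d\mu=0$.

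If $\nu=1$, then $\int P\,d\widehat\mu=\int fu\pi\,d\widehat G_n$. So $\rho\le C\Delta_n$, which is the required bound.

Let $\nu\ge2$. For $0<\rho\le|\beta|$, Taylor's formula in $y$ gives

$$\int P\,d\widehat\mu=\beta^\nu\int F(x,h+u/\beta)\,\pi\,d\widehat G_n=\beta^{\nu-1}\Big(\int fu\pi\,d\widehat G_n+O(\rho^3/|\beta|)\Big).$$

Consequently,

$$\rho\le c|\beta|\quad\text{implies}\quad\rho\le C|\beta|^{1-\nu}\Delta_n. \tag{3.11}$$

Put $b_n=n^{-1/(2\nu)}e^{c_*\ell_n/2}$, and work on $\mathcal E_n$. If $|\beta|\le b_n$, then (3.10) gives $\rho\le2n^{-1/(2\nu)}e^{-c_*\ell_n/2}$. If $|\beta|>b_n$, then (3.10) shows that (3.11) applies. The contribution to the risk is then at most

$$Cn^{-1/2}b_n^{1-\nu}\le Cn^{-1/(2\nu)}e^{-c_*\ell_n/2}.$$

The contribution $O(n^{-1/3})$ of the complement of $\mathcal E_n$ is of smaller order. □

*Proof of Theorem 2.2.* Clearly, (b) implies (a).

Assume (a), and fix an integer $\nu\ge\max(2,1/c)$. Given a large $k$, put $n=\lfloor k^{k/4}\rfloor$, so that $k\ge3\ell_n$. By (3.9), $\sigma_{\nu-1}(k)^2\le C^kn^{-c/2}$. This proves (c).

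Assume now that $\sigma_{j_0}(k)\le k^{-c_1k}$ for all large $k$, where $0<c_1\le1$. Put $k=\lfloor c_2\ell_n\rfloor$, with $0<c_2\le1/100$ to be chosen. The constants $C$ below do not depend on $c_2$.

Compare $\sigma_i(k)$ with $\tau_i=k^{-c_1k8^{i-j_0}}$, for $0\le i\le j_0$. By Theorem 4.1(b), $\sigma_0(k)\ge C^{-k}>\tau_0$. Hence there is $1\le j\le j_0$ such that, with $\tau=\tau_j$,

$$\sigma_j(k)\le\tau,\qquad\sigma_{j-1}(k)>\tau^{1/8},\qquad n^{-2c_2}\le\tau\le n^{-c}. \tag{3.12}$$

Let $P$ attain the minimum that defines $\sigma_j(k)$.

We work on $\mathcal E_n$. If $|\beta|\le n^{-1/(20j_0)}$, then (3.10) already gives a polynomial bound. Otherwise put

$$a=\frac{\widehat\alpha-\alpha}{\beta},\qquad b=\frac{\widehat\beta-\beta}{\beta},\qquad s=|a|+|b|.$$

By (3.10), $s\le2e^{-c_*\ell_n}$. We may assume $s>0$.

Let $R(x)=P(x,a+(1+b)h(x))$. The polynomial $P(x,(y-\alpha)/\beta)^2$ has norm at most $Cn^{1/10}$ and degree at most $2k+2j$. By (3.4), $\int R^2d\widehat G_n\le2\tau^2$. By (3.1), $\int_KR^2dx\le C\tau^2$. Then (3.2) gives $\sup_K|R|\le\tau^{1/2}$.

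The polynomial

$$\widetilde P(x,y)=P(x,a+(1+b)y)-(1+b)^jP(x,y)$$

belongs to $\mathcal P_{k,j-1}$, and $|\widetilde P(x,h(x))|\le2\tau^{1/2}$ on $K$. So $\|\widetilde P\|\le2\tau^{3/8}$, by (3.12). Its linear part in $(a,b)$ is $Q=(a+by)\partial_yP-jbP$. It follows that

$$\|Q\|\le2\tau^{3/8}+Cs^2,\qquad (a+by)\,\partial_y^{i+1}P=(j-i)b\,\partial_y^iP+\partial_y^iQ. \tag{3.13}$$

Fix two nondegenerate closed subintervals of $K$ on which $h$ has disjoint ranges. On at least one of them, $|a+bh|\ge cs$ throughout. On that interval, induction in (3.13) gives

$$|\partial_y^iP(x,h(x))|\le C^k(\tau+\|Q\|/s),\qquad 0\le i\le j .$$

By Taylor's formula in $y$ and Theorem 4.1(b),

$$1=\|P\|\le C^k\big(\tau+s+\tau^{3/8}/s\big).$$

Choose $c_2$ so small that $C^ke^{-c_*\ell_n}\to0$. Then $C^k(\tau+s)\le1/2$, and so $\rho\le s\le2C^k\tau^{3/8}\le n^{-c}$. This proves (b). □

### 3.4. Auxiliary results required for the proof of Theorem 2.4

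For the power model, the number $j$ of powers of $y$ must grow with $n$. Constants in this subsection do not depend on $j$.

**Lemma 3.5.** *Let $\theta_0=p/q$ be a rational interior point of $\Theta$, and let $G$ have a density whose essential infimum exceeds $c_0$. There is a constant $C$, depending on $\theta_0$ and $G$, with the following property. For $C\le j\le k$, there are $j^{-Cjk}\le\gamma\le1$ and $G'\in\mathcal D$ such that, for small $\eta>0$,*
$$\|f_{\theta_0+\eta,\,G'}-f_{\theta_0+(1+\gamma)\eta,\,G}\|_{\mathcal H}\le C\eta^j+(C/k)^{k/2}.$$
*The density of $G'$ is within $2^{-k}$ of that of $G$.*

*Proof.* Write $G^*(z)=\int x^z\,dG(x)$ and $K=[e^{t_0},e^{t_0+T}]$. Put

$$S=(p+q)k,\qquad N=jS,\qquad\kappa=T/N,\qquad\lambda_s=s/q\quad(0\le s<S).$$

For $0\le m<N$, let $U_m$ be the law under which $\log x$ is uniform on $[t_0+m\kappa,\,t_0+(m+1)\kappa]$. Then

$$U_m^*(z)=e^{m\kappa z}U_0^*(z),\qquad U_0^*(z)=e^{t_0z}\,\frac{e^{\kappa z}-1}{\kappa z}.$$

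The discs $|z-\lambda_s|\le1/(3q)$ are disjoint. For large $j$ we have $|\kappa z|\le1$ on them, and hence $|U_0^*|\ge C^{-k}$. On the disc around $\lambda_s$, define

$$\psi(z)=\frac{G^*(\lambda_s+(1+\gamma)(z-\lambda_s))-G^*(z)}{U_0^*(z)} .$$

Then $|\psi|\le C^k\gamma$ for $0<\gamma\le1$.

Let $\Pi(\zeta)=\sum_{m<N}\pi_m\zeta^m$ be the real polynomial for which $\Pi(e^{\kappa z})-\psi(z)$ vanishes to order $j$ at every $\lambda_s$. We estimate it by Theorem 4.2(a), with $\omega(\zeta)=\prod_s(\zeta-e^{\kappa\lambda_s})^j$. The exponential is bi-Lipschitz on the unit disc. So, on the circle around $\lambda_s$,

$$|\omega(e^{\kappa z})|\ge\big((c\kappa)^S\,s!\,(S-1-s)!\big)^j\ge(c\kappa S)^N\ge(c/j)^N .$$

For $|u|\le e$, the coefficients of $(\omega(u)-\omega(\zeta))/(u-\zeta)$, as a polynomial in $\zeta$, are at most $C^N$. Thus $|\pi_m|\le(Cj)^N\gamma$.

The signed measure $\sum_m\pi_mU_m$ therefore has density bounded by $(C_2j)^N\gamma$, for some constant $C_2\ge1$. Take $\gamma=(2C_2j)^{-N}$ and $G'=G+\sum_m\pi_mU_m$. By construction, each entire function

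$$z\mapsto G'^*(\lambda_s+z)-G^*(\lambda_s+(1+\gamma)z) \tag{3.14}$$

vanishes to order $j$ at zero. The case $s=0$ shows that $G'$ has total mass one. So $G'\in\mathcal D$ for large $k$.

Let $1\le m=a+b\le k$. Then $a+b\theta_0=\lambda_s$ for some $s$. The difference

$$M_{ab}(\theta_0+\eta,G')-M_{ab}(\theta_0+(1+\gamma)\eta,G)$$

is the value of (3.14) at $z=b\eta$. That function is bounded by $C^m$ on $|z|\le m$. By the Schwarz lemma, the difference is at most $C^m\eta^j$ in modulus. For $m>k$ it is at most $C^m$. Now apply (3.5). □

**Lemma 3.6.** *There is a constant $C$, depending only on $K$ and $\Theta$, with the following property. Let $\theta,\theta'\in\Theta$ and $C\le j\le k$. Let $p,q$ be coprime integers with $1\le q\le j$ and $|q\theta-p|\le1/j$, and put $\eta=\theta-p/q$. Suppose that two laws $G,G'$ on $K$ satisfy*
$$|M_{ab}(\theta',G')-M_{ab}(\theta,G)|\le\tau\le1/j\quad\text{for }a+b\le Ck .$$
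*Then:*

(a) $\ |\theta'-\theta|\le C(|\eta|+\tau)$;

(b) *if $\eta\ne0$ and $\tau\le|\eta|$, then*
$$|\theta'-\theta|\le j^{-jk}+C^{jk}\Big(\frac k{q|\eta|}\Big)^{2j}\tau .$$

*Proof of the* (a) *part.* Put $\eta'=\theta'-p/q$, $m=\int x^pdG$ and $m'=\int x^pdG'$. Then $m'\ge1$ and $m\le2m'$. Compare the two integrals of $y^q-x^p$. The function $x^{q\eta'}-1$ has constant sign on $K$, and its modulus is at least $c\min(1,q|\eta'|)$. Hence

$$c\min(1,q|\eta'|)\,m'\le Cq|\eta|\,m+2\tau .$$

Divide by $m'$. The right side is then $O(1/j)$, so for large $j$ the minimum equals $q|\eta'|$. Thus $|\eta'|\le C(|\eta|+\tau)$, and (a) follows. □

*Proof of the* (b) *part.* By the preceding argument, $|\eta'|\le C|\eta|$. We construct a polynomial that is very small on the curve $y=x^\theta$ and, up to a similarly small error, has one sign on $y=x^{\theta'}$.

*1) The polynomial.* Put

$$r=\lceil j/q\rceil,\qquad S=qk,\qquad N=2rS,\qquad v_s=4jp+5s\quad(1\le s\le S).$$

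Then $2jk\le N\le4jk$. Let *group $s$* consist of the $2r$ integer pairs $(a,b)$ with

$$aq+bp=v_s,\qquad 0\le b<2rq .$$

These pairs satisfy $b\le4j$, $a\ge0$ and $a+b\le Ck$. Attach to each pair the node

$$\lambda=a+b\theta=v_s/q+b\eta\in[0,Ck].$$

The numbers $b\eta$ have a common sign, and their moduli are at most $4/q$. So the groups lie in increasing order on the line, and nodes of groups $s\ne s'$ are at least $|s-s'|/q$ apart. Nodes within a group are at least $q|\eta|$ apart. Define

$$\omega(z)=\prod_\lambda(z-\lambda),\qquad P(x,y)=\sum_{(a,b)}\frac{x^ay^b}{\omega'(a+b\theta)} .$$

For a node in group $s$,

$$|\omega'(\lambda)|\ge(q|\eta|)^{2r-1}\big((s-1)!\,(S-s)!\,q^{1-S}\big)^{2r}\ge(q|\eta|)^{2r}\Big(\frac k{2e}\Big)^{N-2r}.$$

Since $r\le j$, it follows that

$$k^N\|P\|\le C^N\big(k/(q|\eta|)\big)^{2j}. \tag{3.15}$$

*2) Its size on the first curve.* We have $P(x,x^\theta)=R(\log x)$, where $R(t)=\sum_\lambda e^{\lambda t}/\omega'(\lambda)$. This is a divided difference of order $N-1$ of the function $z\mapsto e^{zt}$. Thus $R(t)=t^{N-1}e^{\zeta t}/(N-1)!$ for some $\zeta\in[0,Ck]$. In particular,

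$$k^N|R(t)|\le(C/j)^N\quad\text{for bounded }t. \tag{3.16}$$

*3) Positivity.* Choose real points $z_0<\dots<z_S$ so that the nodes of group $s$ lie strictly between $z_{s-1}$ and $z_s$. Put

$$I_s(t)=\frac1{2\pi\mathrm i}\int_{\operatorname{Re}z=z_s}\frac{e^{zt}}{\omega(z)}\,dz .$$

By the residue theorem, $I_s(t)-I_{s-1}(t)$ is the sum of $e^{\lambda t}/\omega'(\lambda)$ over group $s$.

On the line of integration, $1/(z-\lambda)$ is the two-sided Laplace transform of $e^{\lambda t}\mathbb 1_{\{t>0\}}$ if $\lambda<z_s$, and of $-e^{\lambda t}\mathbb 1_{\{t<0\}}$ if $\lambda>z_s$. So $I_s$ is the convolution of these $N$ functions. Every group has an even number of nodes, so the minus signs cancel and $I_s\ge0$.

Moreover, $I_0$ vanishes for $t\ge0$, $I_S$ vanishes for $t\le0$, and $I_S-I_0=R$. Hence $I_0,I_S\le|R|$.

We also need the lower bound

$$I_1(t)\ge(Ck)^{-N}\quad\text{for bounded }t. \tag{3.17}$$

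To prove it, choose two nodes $\lambda_-<z_1<\lambda_+$. The convolution of the moduli of their two factors equals $e^{\lambda_-v}/(\lambda_+-\lambda_-)$ for $v\ge0$, and $e^{\lambda_+v}/(\lambda_+-\lambda_-)$ for $v<0$. So it is at least $e^{-Ck|v|}/(Ck)$.

Restrict each of the other $N-2$ variables to the part of its half-line within $1/k$ of zero. Each of their factors then has modulus at least $e^{-C}$, and $|v|\le C+N/k$. Thus $I_1(t)\ge k^{2-N}e^{-CN}/(Ck)$, which gives (3.17).

*4) Its size on the second curve.* For $x\in K$, put

$$t=\frac{\eta'}{\eta}\log x,\qquad u=\frac{\eta-\eta'}{q\eta}\log x .$$

Then $|t|\le C$, $|v_su|\le Ck$ and $|u|\ge c|\theta'-\theta|$. The sign of $u$ does not depend on $x$.

For a pair in group $s$, we have $x^{a+b\theta'}=e^{\lambda t+v_su}$. Summation by parts therefore gives

$$P(x,x^{\theta'})=\sum_{s=1}^{S-1}\big(e^{v_su}-e^{v_{s+1}u}\big)I_s(t)+e^{v_Su}I_S(t)-e^{v_1u}I_0(t).$$

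Every term of the sum has the sign of $-u$. By (3.17), the first term has modulus at least $|u|(Ck)^{-N}$. The two boundary terms are controlled by (3.16). Integrating, we get

$$k^N\Big|\int P(x,x^{\theta'})\,dG'\Big|\ge C^{-N}|\theta'-\theta|-(C/j)^N .$$

By (3.16) and the assumption on the moments, the left side is at most $(C/j)^N+k^N\|P\|\tau$. Together with (3.15), this yields

$$|\theta'-\theta|\le(C/j)^N+C^N\big(k/(q|\eta|)\big)^{2j}\tau .$$

Since $2jk\le N\le4jk$, (b) follows for large $j$. □

### 3.5. Proof of Theorem 2.4

*Proof of the* (a) *part.* Put $j=\lfloor(\log\log n/\log\log\log n)^{1/2}\rfloor$. Whenever $k\asymp\ell_n$, we have

$$\frac{\log n}{j}\asymp jk\log j\asymp L_n,\qquad C^{jk}k^{2j}=n^{o(1)}. \tag{3.18}$$

For the lower bound, apply Lemma 3.5 with $k=\lceil3\ell_n\rceil$ and $\eta=n^{-1/j}$. The two densities are within $O(1/n)$ in $\mathcal H$. By (3.18), the two parameters differ by $\gamma\eta\ge e^{-CL_n}$. Lemma 3.2 gives $r_n\ge e^{-CL_n}$.

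For the upper bound, choose $p/q$ by Theorem 4.2(b). Let $k$ be a sufficiently small multiple of $\ell_n$. By (3.4), Lemma 3.6 applies on $\mathcal E_n$ to $(\theta',G')=(\widehat\theta_n,\widehat G_n)$, with $\tau=n^{-1/4}$.

If $|\eta|\le n^{-1/(12j)}$, part (a) of the lemma gives $|\widehat\theta_n-\theta|\le Cn^{-1/(12j)}$. Otherwise part (b) gives

$$|\widehat\theta_n-\theta|\le j^{-jk}+n^{1/6-1/4+o(1)} .$$

By (3.18), both bounds are at most $e^{-cL_n}$. The complement of $\mathcal E_n$ is negligible. □

*Proof of the* (b) *part.* If $\theta=p/q$, apply Lemma 3.6(a) with $\eta=0$ and a fixed large $j=k$. It gives $\widehat\theta_n-\theta=O_P(n^{-1/2})$.

If $\theta$ is irrational and not a Liouville number, then $|q\theta-p|\ge cq^{-C}$ for all $p$ and all $q\ge1$, with constants depending on $\theta$. Take $j=k=\lceil2\sqrt{\ell_n}\,\rceil$, and choose $p/q$ by Theorem 4.2(b). By (3.4), we can take $\tau=(Ck)^{Ck}\Delta_n=n^{o(1)}\Delta_n$. This is at most $|\eta|$ with probability tending to one. Also,

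$$j^{-jk}=n^{-2+o(1)},\qquad C^{jk}\big(k/(q|\eta|)\big)^{2j}=n^{o(1)} .$$

Lemma 3.6(b) completes the proof. □

*Proof of the* (c) *part.* For integers $M\ge1$, let

$$E_M=\Big\{(\theta,G)\in\Theta\times\mathcal D:\ \sup_nP_{\theta,G}\big(|T_n-\theta|>Mn^{-1/M}\big)\le\tfrac14\Big\}.$$

The set in the theorem is contained in $\bigcup_ME_M$. For each $n$, the law of the sample is continuous in total variation as a function of $(\theta,G)$. So the probabilities above are lower semicontinuous, and $E_M$ is closed.

Suppose that $E_M$ has nonempty interior. The pairs $(\theta_0,G)$ allowed in Lemma 3.5 are dense, so one of them lies in this interior. The two parameter points constructed from it in the proof of (a) converge to it. Hence both belong to $E_M$ for large $n$. Their $\theta$-coordinates differ by at least $e^{-CL_n}>2Mn^{-1/M}$, which contradicts the first assertion of Lemma 3.2. Thus every $E_M$ is nowhere dense. □

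## 4. Appendix: some classical results on approximation and testing

For the analytic facts, see Ransford [11] and Walsh [17]. For Theorem 4.3(a), see Tsybakov [16].

**Theorem 4.1.**

(a) *(Bernstein.) If $h$ is real analytic on a neighbourhood of $K$, there are real polynomials $h_k$ of degree at most $k$ with $\sup_K|h-h_k|\le Ce^{-ck}$.*

(b) *(Bernstein–Walsh.) Let $J\subset\mathbb C$ be a fixed nondegenerate segment. Every polynomial $A$ of degree at most $k$, $k\ge1$, satisfies $\|A\|\le C^k\sup_J|A|$.*

(c) *(Two constants theorem.) Let $J$ be a nondegenerate segment in a disc $B$. There is $\omega\in(0,1)$ such that $\sup_B|f|\le M^{1-\omega}(\sup_J|f|)^\omega$ whenever $f$ is analytic and bounded by $M$ on the concentric disc of twice the radius.*

**Theorem 4.2.**

(a) *(Hermite.) Let $\omega$ be a polynomial of degree $N$. Let $f$ be analytic on and inside a system $\mathcal C$ of simple contours with disjoint interiors that together enclose the zeros of $\omega$. The polynomial of degree less than $N$ that interpolates $f$ at these zeros, with multiplicities, is*
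$$\Pi(\zeta)=\frac1{2\pi\mathrm i}\int_{\mathcal C}\frac{\omega(u)-\omega(\zeta)}{u-\zeta}\,\frac{f(u)}{\omega(u)}\,du .$$

(b) *(Dirichlet.) For every real $\theta$ and integer $j\ge1$, there are coprime integers $p,q$ with $1\le q\le j$ and $|q\theta-p|\le1/j$.*

**Theorem 4.3.**

(a) *The total variation distance between $P^n$ and $Q^n$ is at most $\frac12\big((1+\chi^2(P,Q))^n-1\big)^{1/2}$. The two error probabilities of any test between them sum to at least one minus this distance.*

(b) *(Dvoretzky–Kiefer–Wolfowitz.) The Kolmogorov distance between a law on $\mathbb R$ and the empirical distribution of $n$ independent observations from it exceeds $t$ with probability at most $Ce^{-2nt^2}$.*
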